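\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\IP{\mathbb P}\def\IE{\mathbb E}\def\IR{\mathbb R}\def\IZ{\mathbb Z}\def\IL{\mathbb L}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cR{\mathcal R}\def\cV{\mathcal V}
\def\ve{\varepsilon}\def\ov{\overline}\def\un{\underline}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\begin{center}
{\bf LARGE DEVIATIONS FOR THE INFINITE VACANT CLUSTER\\ OF RANDOM INTERLACEMENTS}
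\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the vacant set of random interlacements on $\IZ^d$, $d\ge3$, at any level below the critical one. We prove a large deviation principle at speed $N^{d-2}$ for the macroscopic density profile of its infinite cluster. The rate function is the Dirichlet energy of the square root of the level at which the prescribed density would be typical. In particular, we obtain the exact exponential cost of an excess of sites disconnected from infinity in a large box, which answers a question of Sznitman. We also obtain the exact cost of a deficit of such sites, and describe the occupation times under either conditioning. The proof controls the local level of the interlacements along most lines parallel to the axes. It requires no coarse graining of the regions that the interlacements enclose.
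\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Random interlacements can change their intensity throughout a region of size $N$ at an exponential cost of order $N^{d-2}$, see \cite{LiSz}. This mechanism underlies a number of sharp asymptotics for disconnection events, see for instance \cite{Sz17}, \cite{NiSz}, \cite{ChNi20}, \cite{SzExc}, \cite{SzBub}. The upper bounds in these works concern disconnection from the boundary of a box of size comparable to $N$. Here we study the infinite cluster of the vacant set itself, and determine the cost of every macroscopic density profile that it may have.

Let $\cI^u$ denote the random interlacements at level $u$ on $\IZ^d$, $d\ge3$, and $\cV^u=\IZ^d\setminus\cI^u$ the vacant set. We write $u_*\in(0,\infty)$ for the percolation threshold of the vacant set \cite{Sz10}, \cite{SiSz}, and assume that
\begin{equation}\label{0.1}
0<u<u_*.
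\end{equation}
Let $\cC^u_\infty$ be the set of sites whose component in $\cV^u$ is infinite. It is a.s.~connected \cite{Te}. Set
\begin{equation}\label{0.2}
\theta_0(v)=\IP[0\notin\cC^v_\infty],\qquad v\ge0,
\end{equation}
and let $\ov\theta_0$ be the right-continuous version of $\theta_0$. The function $\theta_0$ is continuous and strictly increasing on $[0,u_*]$, and equals $1$ on $(u_*,\infty)$. We make no assumption on the value of $\theta_0(u_*)$.

The result closest to ours is the following. Let $D=[-1,1]^d$ and $D_N=(ND)\cap\IZ^d$. Let $\cC^u_R$ consist of the sphere $\{|x|_\infty=R\}$ and the sites that $\cV^u$ connects to it. Sznitman's upper bound \cite[Theorem 5.1]{SzBub}, his lower bound \cite{SzBulk}, \cite{SzC1}, and the sharpness of the phase transition, proved afterwards by Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira \cite{DGRST}, together show that for $\theta_0(u)\le\nu<1$,
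\begin{gather}
\lim_N N^{2-d}\log\IP\big[|D_N\setminus\cC^u_{2N}|\ge\nu|D_N|\big]=-\ov J_{u,\nu},\quad\text{where}\label{0.3}\\
\ov J_{u,\nu}=\min\Big\{\cD(\varphi);\ \varphi\in D^1(\IR^d),\ \varphi\ge0,\ \big\langle\ov\theta_0((\sqrt u+\varphi)^2)\big\rangle_D\ge\nu\Big\}.\label{0.4}
\end{gather}
Here $\langle\cdot\rangle_D$ is the average over $D$, $\cD(\varphi)=\frac1{2d}\int_{\IR^d}|\nabla\varphi|^2dz$, and $D^1(\IR^d)$ is the space of functions in $L^{2d/(d-2)}(\IR^d)$ with square integrable gradient. One may replace $2N$ by any fixed multiple of $N$. Whether one may replace $\cC^u_{2N}$ by $\cC^u_\infty$ is asked in \cite{SzExc} and again in \cite[Remark 5.2 2)]{SzBub}. Deviations in the opposite direction are not covered by these works: the upper bound of \cite{SzBulk} relies on the event being of excess type, even for local functionals, see Remark 5.5 of that reference.

Our object of study is the profile
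\begin{equation}\label{0.5}
m_N(z)=1\{\lfloor Nz\rfloor\notin\cC^u_\infty\},\qquad z\in\IR^d.
\end{equation}
It takes values in $\cK=\{m\in L^\infty(\IR^d);\,0\le m\le1\}$, which is compact and metrizable in the weak-$*$ topology. We convert densities into square roots of levels with the continuous map $\Psi:[0,1]\to[0,\sqrt{u_*}]$ determined by
\begin{equation}\label{0.6}
\theta_0\big(\Psi(s)^2\big)=s\wedge\theta_0(u_*).
\end{equation}
Our main result, Theorem \ref{theo5.1}, states that {\it $m_N$ satisfies a large deviation principle on $\cK$, at speed $N^{d-2}$, with the good rate function}
\begin{equation}\label{0.7}
I_u(m)=\begin{cases}\displaystyle\frac1{2d}\int_{\IR^d}|\nabla\Psi(m)|^2\,dz,&\text{if }\Psi(m)-\sqrt u\in D^1(\IR^d),\\[1ex] \infty,&\text{otherwise.}\end{cases}
\end{equation}
For Bernoulli percolation, large deviation principles describing the macroscopic geometry of clusters are due to Cerf \cite{Ce}. They hold at speed $N^{d-1}$ and involve a surface energy.

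Now let $D$ be any bounded Borel set of positive volume with Lebesgue-null boundary. We deduce in Corollary \ref{cor5.3} that
\begin{align}
\lim_N N^{2-d}\log\IP\big[|D_N\setminus\cC^u_\infty|\ge\nu|D_N|\big]&=-\ov J_{u,\nu},\quad\text{for }\theta_0(u)\le\nu<1,\label{0.8}\\
\lim_N N^{2-d}\log\IP\big[|D_N\setminus\cC^u_\infty|\le\nu|D_N|\big]&=-\un J_{u,\nu},\quad\text{for }0<\nu\le\theta_0(u),\label{0.9}
\end{align}
where
\begin{equation}\label{0.10}
\un J_{u,\nu}=\min\Big\{\cD(\varphi);\ \varphi\in D^1(\IR^d),\ 0\le\varphi\le\sqrt u,\ \big\langle\theta_0((\sqrt u-\varphi)^2)\big\rangle_D\le\nu\Big\}.
\end{equation}
For the cube, (\ref{0.8}) answers the question of \cite{SzExc}, \cite{SzBub}. It also implies the upper bound in (\ref{0.3}), which we do not use. We further show that, conditionally on either event, the occupation-time profile is close to $\Psi(m)^2$ for some optimal $m$. A result of this kind for the disconnection of a macroscopic body was obtained by Chiarini and Nitzschner \cite{ChNi20}. Finally, Corollary \ref{cor5.4} gives the version of (\ref{0.8}) for the simple random walk.

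We now comment on the proof. The regions that the interlacements cut off can be very irregular. In \cite{SzBub} they are accounted for by a set of low complexity, built with the method of enlargement of obstacles and the resonance sets of \cite{NiSz}. We argue differently. The only cost that we compute exactly is that of the occupation-time profile: by Li and Sznitman \cite{LiSz}, a profile $f^2$ costs $\cD(f)$. We then show that, up to negligible events, most columns of mesoscopic boxes have the following property. In {\it every} box of the column the local level is close to a smoothed version of $f^2$, and the vacant set behaves typically for that level. Along such a column, the infinite cluster can only disappear where the level reaches $u_*$. Hence the function equal to $f$ where the infinite cluster is present, and to $\sqrt{u_*}$ elsewhere, has no jumps along lines. Its energy is therefore at most $\cD(f)$, and this function is $\Psi(m)$. The same argument applies to any union of large clusters. This yields the uniqueness of the giant cluster in a box of size $R$ outside an event of probability $e^{-cR^{d-2}}$, and so handles the connection to infinity.

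Several ingredients are borrowed. Columns of boxes of side $(N\log N)^{1/(d-1)}$, and super-exponential bounds on the number of bad boxes, come from \cite{Sz17}. The comparison of spatial averages with a local level comes from \cite{SzBulk}. Our coupling in Section 2 is a variant of the soft local time couplings of \cite{PoTe}, \cite{CGPV}, \cite{Sz17}. Gluing clusters by means of their density is in the spirit of Pisztora \cite{Pi}. The estimate of Section 3 plays the role of the two-block estimate of hydrodynamic large deviations \cite{KOV}.

The article is arranged as follows. Section 1 states the results that we quote. Section 2 shows that bad boxes are rare, and Section 3 controls the local levels along columns. Section 4 identifies the scaling limits of unions of clusters and treats the connection to infinity. Section 5 proves the large deviation principle and its corollaries.

The letters $c,c'$ stand for positive constants whose values may vary. They depend only on $d$, unless further parameters are displayed.

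\section{Notation and some known results}

This section gathers what we need about the walk, the vacant set, Sobolev functions and occupation times.

We write $B(x,R)$ and $S(x,R)$ for the closed ball and the sphere in $\IZ^d$ for the sup-norm, and $e_1,\dots,e_d$ for the canonical basis. A {\it cluster} is a nearest-neighbor connected component, of $\cV^u$ unless another set is named. For functions on $\IZ^d$ we set $\langle V,F\rangle=\sum_xV(x)F(x)$, $\nabla_iF=F(\cdot+e_i)-F$, and $\cE(F)=\frac1{2d}\sum_i\|\nabla_iF\|_2^2$. The Sobolev inequality on $\IZ^d$ reads
\begin{equation}\label{1.1}
\|\varphi\|^2_{2d/(d-2)}\le c\,\cE(\varphi),\quad\text{for finitely supported }\varphi.
\end{equation}
For a sequence of events $\cA_N$ we use the shorthand
\[
\cost(\cA_N)=-\limsup_NN^{2-d}\log\IP[\cA_N]\in[0,\infty].
\]

Let $P_x$ be the law of the continuous-time simple random walk with unit jump rate started at $x$, and $g$ its Green function. For finite non-empty $A$, let $\capa(A)$ be its capacity and $\ov e_A$ its normalized equilibrium measure. The capacity of $B(x,R)$ is of order $R^{d-2}$. By \cite[Proposition 1.5]{Sz17}, for $\ve\in(0,1)$ there is a $K_0(\ve)\ge2$ with the following property. Let $K\ge K_0(\ve)$ and $R\ge1$, and let $A$ be finite, with connected complement and $A\cap B(x,KR)=B(x,R)$. Consider either $\ov e_A$, or the entrance distribution in $A$ of the walk started outside $A\cup B(x,KR)$. Then
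\begin{equation}\label{1.2}
\begin{array}{l}
\text{this measure, conditioned on $B(x,R)$, has a density with respect}\\
\text{to $\ov e_{B(x,R)}$ with values in $[1-\ve/2,1+\ve/2]$.}
\end{array}
\end{equation}

We denote by $\cL^v$ the field of occupation times of the continuous-time interlacements at level $v\ge0$, so that $\cV^v=\{\cL^v=0\}$. On a finite set $A$ it is constructed as follows. One attaches independent walks with initial law $\ov e_A$ to the points (the labels) of a Poisson process of intensity $\capa(A)$ on $\IR_+$. One then adds up the occupation times of the walks with label at most $v$.

We set $p=1-\theta_0$ on $[0,\infty)$, $p=1$ on $(-\infty,0)$, and $a_*=\sqrt{u_*}$. By \cite{Te}, see also the Introduction of \cite{SzBub},
\begin{equation}\label{1.3}
\text{$p$ is non-increasing, continuous on $(-\infty,u_*]$, and vanishes on $(u_*,\infty)$.}
\end{equation}
In particular $p$ is upper semicontinuous. It is positive on $[0,u_*)$. It is strictly decreasing on $[0,u_*]$, because the trajectories with label in $(v,v+s]$ are independent of $\cV^v$, so that $p(v+s)\le e^{-s/g(0,0)}p(v)$.

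Let ${\rm Exist}(R,v)$ be the event that $\cV^v\cap B(0,R)$ has a cluster of diameter at least $R/5$. Let ${\rm Unique}(R,v,v')$ be the event that any two clusters of $\cV^v\cap B(0,R)$ of diameter at least $R/10$ are connected in $\cV^{v'}\cap B(0,2R)$. By \cite[Theorem 1.2]{DGRST}, for $0<v'<v<u_*$ and $R\ge1$,
\begin{equation}\label{1.4}
\IP[{\rm Exist}(R,v)\cap{\rm Unique}(R,v,v')]\ge1-c(v,v')\,e^{-R^c}.
\end{equation}

We define
\[
\cF_u=\{f\ge0;\ f-\sqrt u\in D^1(\IR^d)\},
\]
and use four standard facts, see \cite[Chapters 6 and 8]{LiLo} and \cite[Section II.6]{Ga}.
\begin{itemize}
\item Each element of $D^1(\IR^d)$ is a limit, in energy and a.e., of functions in $C_c^\infty(\IR^d)$.
\item A sequence in $D^1(\IR^d)$ with bounded energy has a subsequence converging in $L^2_{\rm loc}$ and a.e.~to an element of $D^1(\IR^d)$, and $\cD$ is lower semicontinuous along it.
\item The gradients of two functions in $H^1_{\rm loc}$ agree a.e.~on the set where the functions agree.
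\item A function in $H^1_{\rm loc}(\IR^d)$ with finite energy differs by a constant from an element of $D^1(\IR^d)$.
\end{itemize}

The next two statements hold for every $u>0$. The first goes back to the variational formula for the Laplace transform in \cite{LiSz}; we include a short proof.

\begin{lemma}\label{lem1.1}
Let $V$ be finitely supported and $\Gamma\in\IR$. If $\langle V,(\sqrt u+\varphi)^2\rangle\le\Gamma+\cE(\varphi)$ for all finitely supported $\varphi$, then $\IE[e^{\langle V,\cL^u\rangle}]\le e^\Gamma$.
\end{lemma}

\begin{proof}
Let $A$ be the support of $V$, and $q$ the quadratic form on $\IR^A$ whose matrix is the inverse of $(g(x,y))_{x,y\in A}$. Since $q(\xi)$ is the infimum of $\cE$ over the finitely supported extensions of $\xi$, we have $\langle V,(\sqrt u+\xi)^2\rangle\le\Gamma+q(\xi)$ on $\IR^A$. In particular $q(\xi)-s\langle V,\xi^2\rangle$ is positive definite for $0<s<1$.

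Let $\xi$ be a Gaussian vector with density proportional to $e^{-q}$, independent of $\cL^u$. The isomorphism theorem \cite{Sz12} states that $\cL^u+\xi^2$ and $(\sqrt u+\xi)^2$ have the same law on $A$. Thus $\IE[e^{s\langle V,\cL^u\rangle}]$ is a ratio of two Gaussian integrals with the same quadratic part, and equals
\[
\exp\sup_{\xi\in\IR^A}\big\{s\langle V,(\sqrt u+\xi)^2\rangle-q(\xi)\big\}\le e^{s\Gamma}.
\]
Let $s\to1$ and use Fatou's lemma.
\end{proof}

Let $\cM$ be the space of positive Radon measures on $\IR^d$ with the vague topology, and
\begin{equation}\label{1.5}
\rho_N=N^{-d}\sum_{x\in\IZ^d}\cL^u(x)\,\delta_{x/N}\in\cM.
\end{equation}
By \cite[Theorem 5.8]{LiSz}, the restriction of $\rho_N$ to a closed cube $Q$ satisfies a large deviation principle at speed $N^{d-2}$, for the weak topology. The rate of $\mu$ is the infimum of $\cD(\varphi)$ over the $\varphi\in H^1(\IR^d)$ with $\sqrt u+\varphi=(d\mu/dz)^{1/2}$ a.e.~on $Q$. It is infinite if $\mu$ is not absolutely continuous. We use this theorem in the following form.

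\begin{proposition}\label{prop1.2}
{\rm i)} For each $J<\infty$ there is a compact $C\subseteq\cM$ with $\cost(\rho_N\notin C)\ge J$.

{\rm ii)} If $\cost(\rho_N\in O)\le J<\infty$ for all neighborhoods $O$ of $\rho$, then $\rho=f^2dz$ with $f\in\cF_u$ and $\cD(f)\le J$.

{\rm iii)} If $O$ is a neighborhood of $u\,dz$, then $\cost(\rho_N\notin O)>0$.

{\rm iv)} If $f\in\cF_u$, $f-\sqrt u$ has compact support, and $O$ is a neighborhood of $f^2dz$, then $\liminf_NN^{2-d}\log\IP[\rho_N\in O]\ge-\cD(f)$.
\end{proposition}

\begin{proof}
By (\ref{1.1}) and H\"older's inequality, $\sum_{B(0,R)}(\sqrt u+\varphi)^2\le cR^2(uR^{d-2}+\cE(\varphi))$. By Lemma \ref{lem1.1}, the probability that $\rho_N([-M,M]^d)>cM^d(u+J)$ is thus at most $e^{-J(MN)^{d-2}}$. Summing over the integers $M\ge1$ gives i).

For ii), let $(\zeta_j)$ be a sequence in $C_c(\IR^d)$ that separates Radon measures. Apply the upper bound of \cite{LiSz}, in a large cube, to the closed set $\{\mu;\,|\int\zeta_j\,d(\mu-\rho)|\le1/n\text{ for }j\le n\}$. We find $\varphi_n\in H^1(\IR^d)$ with $\cD(\varphi_n)\le J+1/n$ such that $(\sqrt u+\varphi_n)^2dz$ lies in this set. If $\varphi$ is a subsequential limit of $\varphi_n$, then $f=|\sqrt u+\varphi|$ has the required properties.

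By ii), each $\rho\ne u\,dz$ has a neighborhood of positive cost. Together with i) this gives iii). Finally, iv) is the lower bound of \cite{LiSz}, since a basic vague neighborhood only involves the restriction to some cube.
\end{proof}

\section{Good boxes}

In this section we show that in nearly all mesoscopic boxes the clusters have the densities that the average occupation time of the box predicts. The main statement is Proposition \ref{prop2.3}.

We begin with a decoupling statement. In each of several distant boxes, the occupation field is squeezed between two interlacement processes, at levels close to some random value.

\begin{proposition}\label{prop2.1}
Given $\eta\in(0,1)$ and $T\ge1$, there are integers $K$ and $R_0$ with the following property. Let $R\ge R_0$ and $u'\in(0,T]$, and let $X\subseteq\IZ^d$ be a finite set of points at mutual sup-distance at least $KR$. One can construct on a common probability space a copy of $\cL^{u'}$ on $\bigcup_{x\in X}B(x,R)$, random variables $t_x\ge0$, and triples $(\un\cL_x,\ov\cL_x,1_{H_x})$ that are independent as $x$ varies in $X$, so that:

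{\rm i)} $\un\cL_x=(\un\cL_x^v)_{v\ge0}$ and $\ov\cL_x=(\ov\cL_x^v)_{v\ge0}$ each have the law of $(\cL^v)_{v\ge0}$ on $B(x,R)$;

{\rm ii)} the events $H_x^c$ and $\{|t_x-u'|>\eta\}$ have probability at most $e^{-c(\eta,T)R^{d-2}}$;

{\rm iii)} on $H_x$, for all $v\in[0,T]$, one has on $B(x,R)$
\[
\un\cL^v_x\le\cL^{u'}\ \text{ if }v\le t_x-\eta,\qquad\cL^{u'}\le\ov\cL^v_x\ \text{ if }v\ge t_x+\eta.
\]
\end{proposition}

\begin{proof}
Set $\sigma=\eta/3$, $\ve=\sigma/(2T+4)$ and $\kappa=\capa(B(0,R))$. The walk started outside $B(0,K'R)$ hits $B(0,R)$ with probability at most $q=c(K')^{2-d}$. We choose an integer $K'\ge K_0(\ve)$ so large that $q<1$ and $Tq/(1-q)\le\sigma/4$, and we set $K=3K'$.

Let $A=\bigcup_{x\in X}B(x,R)$. An {\it excursion at $x$} is a piece of trajectory from an entrance in $B(x,R)$ to the next exit from $B(x,K'R)$. We order the excursions of the interlacements, at all levels, by label and then by time.

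We sample these excursions by rejection. To each $x\in X$ we attach, independently, an i.i.d.~list $(Z_{x,j},\tau_{x,j})_{j\ge1}$. Here $Z_{x,j}$ is a walk with initial law $\ov e_{B(x,R)}$ stopped on leaving $B(x,K'R)$, and $\tau_{x,j}$ is an independent uniform variable on $[0,1]$. An entry is {\it marked} if $\tau_{x,j}\le1-\ve$.

Given the excursions produced so far, we first use extra randomness to decide whether the next one belongs to a new trajectory, and at which $x$ it takes place. By (\ref{1.2}), the conditional law of its starting point has a density $h$, with values in $[1-\ve/2,1+\ve/2]$, with respect to $\ov e_{B(x,R)}$. We read the unread entries of the list of $x$ in order, and accept the first one with $\tau_{x,j}\le h(Z_{x,j}(0))/(1+\ve/2)$. The accepted path has the correct conditional law. The unread entries remain i.i.d.~and independent of the past. A marked entry is never rejected. Adding independent Poisson labels, we obtain a copy of $(\cL^v)_{v\ge0}$ on $A$.

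Let $\Lambda_x(s)$, $\Lambda'_x(s)$ and $\Lambda''_x(s)$ be the occupation fields on $B(x,R)$ of the first $\lfloor s\kappa\rfloor$ entries, marked entries and accepted entries, respectively. They vanish for $s\le0$. Let $\kappa\,t_x(v)$ be the number of excursions at $x$ with label at most $v$. Then $\cL^v=\Lambda''_x(t_x(v))$ on $B(x,R)$. We set $t_x=t_x(u')$. In the rest of the proof, {\it likely} means of probability at least $1-e^{-c(\eta,T)R^{d-2}}$ for large $R$.

Let $E_x$ be the event that at most $\sigma\kappa-1$ of the first $\lfloor(T+2)\kappa\rfloor$ entries of the list of $x$ are unmarked. It is likely by Chernoff's bound. As marked entries are accepted, on $E_x$ we have
\begin{equation}\label{2.1}
\Lambda'_x(s-\sigma)\le\Lambda''_x(s)\le\Lambda_x(s+\sigma),\quad\text{for }0\le s\le T+1.
\end{equation}
The number of trajectories with label at most $v$ that enter $B(x,R)$ is Poisson with mean $v\kappa$. Each contributes at least one excursion at $x$, and its number of such excursions is dominated by a geometric variable with mean $1/(1-q)$. Chernoff's bound on a grid of mesh $\sigma/2$, and monotonicity in $v$, show that
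\begin{equation}\label{2.2}
\Big\{\sup_{v\le T}|t_x(v)-v|\le\sigma\Big\}\text{ is likely.}
\end{equation}

Now apply this construction with $X$ reduced to one point. By (\ref{2.1}) and (\ref{2.2}), it gives a joint law for processes $(\Lambda,\Lambda',\cL)$ under which it is likely that
\[
\Lambda'(v-2\sigma)\le\cL^v\le\Lambda(v+2\sigma),\quad\text{for all }v\in[0,T].
\]
The processes $\Lambda$ and $\Lambda'$ have the same law. Return to a general $X$. Using fresh independent randomness for each $x$, we can thus sample $\ov\cL_x$ given $\Lambda_x$ so that $(\Lambda_x,\ov\cL_x)$ is distributed as $(\Lambda',\cL)$. Likewise we sample $\un\cL_x$ given $\Lambda'_x$ so that $(\Lambda'_x,\un\cL_x)$ is distributed as $(\Lambda,\cL)$. The event
\[
H_x=E_x\cap\big\{\Lambda_x(v-2\sigma)\le\ov\cL^v_x\text{ and }\un\cL^v_x\le\Lambda'_x(v+2\sigma)\text{ for all }v\in[0,T]\big\}
\]
is then likely. The triple attached to $x$ depends only on the list of $x$ and on the fresh randomness for $x$, so the triples are independent. We have proved i) and ii).

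On $H_x$, if $t_x+3\sigma\le v\le T$, then $\Lambda''_x(t_x)\le\Lambda_x(t_x+\sigma)\le\ov\cL^v_x$. If $v\le T$ and $v+3\sigma\le t_x$, then $\un\cL^v_x\le\Lambda'_x(v+2\sigma)\le\Lambda''_x(v+3\sigma)\le\Lambda''_x(t_x)$. This is iii).
\end{proof}

From now on we use the scales
\begin{equation}\label{2.3}
L=\lfloor(N\log N)^{1/(d-1)}\rfloor,\qquad r=\lfloor\sqrt L\rfloor,\qquad n=(N/L)^{d-1}\sim N^{d-2}/\log N,
\end{equation}
and the boxes $B_x=(x+[0,L)^d)\cap\IZ^d$, $x\in L\IZ^d$. The {\it neighbors} of $B_x$ are the boxes $B_{x\pm Le_i}$. For a non-negative field $\lambda$ on $B(x,3L)$ we define three quantities:
\begin{itemize}
\item $\ell_x(\lambda)$ is the average of $\lambda$ over $B_x$ (we also use this notation for signed fields);
\item $\alpha_x(\lambda)$ is the fraction of sites $y\in B_x$ joined to $S(y,r)$ by a path in $\{\lambda=0\}$;
\item $\beta_x(\lambda)$ is the largest $\beta$ such that a single cluster of $\{\lambda=0\}\cap B(x,3L)$ has at least $\beta L^d$ sites in $B_x$ and in each of its neighbors. It is $0$ if there is no cluster.
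\end{itemize}
The first is non-decreasing in $\lambda$, and the other two are non-increasing. We call $\ell_x(\cL^u)$ the {\it local level} of $B_x$. For $\delta\in(0,1)$, the box $B_x$ is {\it $\delta$-good} if
\begin{equation}\label{2.4}
\alpha_x(\cL^u)\le p\big(\ell_x(\cL^u)-\delta\big)+\delta\quad\text{and}\quad\beta_x(\cL^u)\ge p\big(\ell_x(\cL^u)+\delta\big)-\delta.
\end{equation}
Otherwise it is {\it $\delta$-bad}.

\begin{lemma}\label{lem2.2}
Let $v\ge0$ and $\eta\in(0,1)$. Outside an event whose probability decays faster than any power of $L$, the field $\lambda=\cL^v$ satisfies
\begin{equation}\label{2.5}
|\ell_x(\lambda)-v|\le\eta,\qquad\alpha_x(\lambda)\le p(v-\eta)+\eta,\qquad\beta_x(\lambda)\ge p(v+\eta)-\eta.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $v>0$ and $x=0$. The set $\{\rho;\,|\rho([0,1)^d)-v|\le\eta\}$ is a vague neighborhood of $v\,dz$. So the first bound follows from Proposition \ref{prop1.2} iii), with $v,L$ in place of $u,N$.

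Next we show that, with an exceptional probability of the stated kind,
\begin{equation}\label{2.6}
p(v+\eta)-\eta\le\alpha_0(\cL^v)\le p(v-\eta)+\eta.
\end{equation}
Take $K$ from Proposition \ref{prop2.1} for the parameters $\eta/2$ and $T=v+1$. Split $B_0$ into its $(Kr)^d$ residue classes modulo $Kr$. Each has at least $c(K)L^{d/2}$ points. We apply Proposition \ref{prop2.1} to one class, with $R=r$ and $u'=v$. Except with probability at most $2L^de^{-c(\eta,v)r^{d-2}}$, we have $\un\cL_y^{(v-\eta)_+}\le\cL^v\le\ov\cL_y^{v+\eta}$ on $B(y,r)$ for all $y$ in the class. The indicators counted by $\alpha_0(\cL^v)$ then lie between two i.i.d.~Bernoulli families. Their parameters tend to $p(v+\eta)$ and $p(v-\eta)$ as $r\to\infty$. Hoeffding's inequality and a union bound over the classes give (\ref{2.6}).

The bound on $\beta_0$ is trivial if $v+\eta>u_*$. Otherwise set $v_1=v+\eta/2<u_*$. By (\ref{1.4}) we may assume that the translates of ${\rm Exist}(r,v_1)$ and ${\rm Unique}(2r,v_1,v)$ by all $y\in B(0,2L)$ occur. For each such $y$, there is a cluster of $\cV^{v_1}\cap B(y,r)$ of diameter at least $r/5$. Any two such clusters, attached to $y$ and to a site equal or adjacent to $y$, are connected in $\cV^v\cap B(y,4r)$. Hence all $y\in B(0,2L)$ joined to $S(y,r)$ in $\cV^{v_1}$ belong to one cluster of $\cV^v\cap B(0,3L)$. It remains to apply the lower bound in (\ref{2.6}), with $v_1$ and $\eta/2$, to $B_0$ and its neighbors.
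\end{proof}

For an integer $M\ge1$ we set $\IL_M=L\IZ^d\cap[-MN,MN]^d$.

\begin{proposition}\label{prop2.3}
Let $M\ge1$ and $\delta\in(0,1)$. Let $\cB_N$ be the event that $B_x$ is $\delta$-bad for more than $\delta n/2$ points $x\in\IL_M$. Then $\cost(\cB_N)=\infty$.
\end{proposition}

\begin{proof}
Take $K$ from Proposition \ref{prop2.1} for $\eta=\delta/6$ and $T=u_*+1$. Split $\IL_M$ into $(3K)^d$ residue classes modulo $3KL$. We apply Proposition \ref{prop2.1} to one class, with $R=3L$ and $u'=u$. Let $G_x$ be the event that $H_x$ occurs, and that $\un\cL^v_x$ and $\ov\cL^v_x$ satisfy (\ref{2.5}) for all $v$ in the grid $\eta\IZ\cap[0,T]$. These events are independent. By Lemma \ref{lem2.2}, each fails with probability at most $q_N$, where $\log(1/q_N)/\log N\to\infty$.

We check that $B_x$ is $\delta$-good on $G_x$. Write $\ell=\ell_x(\cL^u)$. If $t_x\le T-2\eta$, there are grid points $v_-\le v_+\le v_-+4\eta$ with $\un\cL_x^{v_-}\le\cL^u\le\ov\cL_x^{v_+}$ on $B(x,3L)$; one takes $v_-=0$ when $t_x<\eta$. By monotonicity, $v_--\eta\le\ell\le v_++\eta$, and
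\begin{align*}
\alpha_x(\cL^u)&\le p(v_--\eta)+\eta\le p(\ell-6\eta)+\eta,\\
\beta_x(\cL^u)&\ge p(v_++\eta)-\eta\ge p(\ell+6\eta)-\eta.
\end{align*}
If $t_x>T-2\eta$, then $\un\cL_x^v\le\cL^u$ for a grid point $v\ge T-4\eta$. Since $v-\eta>u_*$, we get $\ell>u_*$ and $\alpha_x(\cL^u)\le\eta$. So (\ref{2.4}) holds in both cases.

On $\cB_N$, some class contains at least $j=\lceil\delta n/(2(3K)^d)\rceil$ bad boxes. Hence
\[
\IP[\cB_N]\le(3K)^d\big((3MN)^dq_N\big)^j,
\]
and the claim follows from (\ref{2.3}).
\end{proof}

\section{Local levels along columns}

We now compare the local levels with a macroscopic average of the occupation field. An estimate valid for most boxes would not suffice, since a single layer of boxes can block all connections. Proposition \ref{prop3.2} gives an estimate that is uniform along most columns.

Fix an even smooth probability density $\phi$ supported in $[-1,1]^d$, with $\phi(0)>0$. For $\ve\in(0,1]$ set $\phi_\ve=\ve^{-d}\phi(\cdot/\ve)$, and let $\pi=\pi_{N,\ve}$ be the probability on $\IZ^d$ proportional to $\phi_\ve(\cdot/N)$. A {\it column} in direction $i$ is a set $\IL_M\cap(x+\IZ e_i)$ with $x\in\IL_M$; we identify it with the corresponding family of boxes. For large $N$ there are at most $(3M)^{d-1}n$ columns in each direction. For $F:\IZ^d\to\IR$ we define
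\begin{equation}\label{3.1}
\Delta_i(F)=\frac1n\sum_{\text{columns $C$ in direction }i}\ \max_{x\in C}\big|\ell_x(F-\pi*F)\big|.
\end{equation}

\begin{lemma}\label{lem3.1}
For $M\ge1$, $\ve\in(0,1]$, large $N$, and all finitely supported $\varphi$,
\begin{equation}\label{3.2}
\Delta_i\big((\sqrt u+\varphi)^2\big)\le c(M)\,\ve^{1/d}\big(u+N^{2-d}\cE(\varphi)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $f=\sqrt u+\varphi$, $F=f^2$, $H=F-\pi*F$, $h=\lfloor\ve N\rfloor\ge1$, $q=d/(d-1)$ and $W_j=B(0,jMN)$. We have $\nabla_jF=(f+f(\cdot+e_j))\nabla_j\varphi$ and $\frac1q=\frac12+\frac{d-2}{2d}$. So H\"older's inequality and (\ref{1.1}) give
\[
\Gamma:=\max_j\|\nabla_jF\|_{\ell^q(W_4)}\le c(M)\big(uN^{d-2}+\cE(\varphi)\big).
\]
The measure $\pi$ is supported in $B(0,h)$. For $y$ in this ball, $F(\cdot+y)-F$ is a sum of at most $dh$ shifted gradients of $\pm F$. Therefore
\[
\|H\|_{\ell^q(W_3)}\le dh\,\Gamma,\qquad\|\nabla_iH\|_{\ell^q(W_3)}\le2\Gamma.
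\]
For each lattice line $\gamma$ in direction $i$ that meets $W_2$, let $y_\gamma$ maximize $|H|$ on $\gamma\cap W_2$. Let $\Sigma_\gamma=\{y_\gamma+je_i;\,0\le j<h\}\subseteq W_3$. Then
\[
|H(y_\gamma)|\le\sum_{y\in\Sigma_\gamma}\big(h^{-1}|H(y)|+|\nabla_iH(y)|\big).
\]
The segments $\Sigma_\gamma$ are disjoint and contain at most $c(M)\ve N^d$ sites in total. By H\"older's inequality,
\[
\sum_\gamma|H(y_\gamma)|\le c(M)\,\ve^{1/d}N\,\Gamma.
\]
The boxes of a column $C$ lie in $W_2$ and are crossed by the same $L^{d-1}$ lines. So $\max_{x\in C}|\ell_x(H)|$ is at most the average of $|H(y_\gamma)|$ over these lines. Since $nL^{d-1}=N^{d-1}$, we obtain $\Delta_i(F)\le c(M)\ve^{1/d}N^{2-d}\Gamma$.
\end{proof}

Let $\cR_N(M,\delta,\ve)$ be the event that in each direction, all but at most $\delta n$ columns consist of $\delta$-good boxes $B_x$ with $|\ell_x(\cL^u-\pi*\cL^u)|\le\delta$.

\begin{proposition}\label{prop3.2}
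For all $M\ge1$ and $\delta\in(0,1)$, $\ \lim_{\ve\to0}\cost\big(\cR_N(M,\delta,\ve)^c\big)=\infty$.
\end{proposition}

\begin{proof}
Choose one box and one sign in each column. This represents $\Delta_i(F)$ as the maximum of $\langle V,F\rangle$ over a family of finitely supported functions $V$ that does not depend on $F$. By (\ref{2.3}), the size of this family is at most $(6MN)^{(3M)^{d-1}n}\le e^{c'(M)N^{d-2}}$. By (\ref{3.2}), Lemma \ref{lem1.1} applies to $N^{d-2}V/(c(M)\ve^{1/d})$ with $\Gamma=uN^{d-2}$. Chebyshev's inequality and a union bound yield
\[
\cost\big(\Delta_i(\cL^u)>\delta^2/2\big)\ge\frac{\delta^2}{2c(M)\ve^{1/d}}-u-c'(M).
\]
The right-hand side tends to infinity as $\ve\to0$. When $\Delta_i(\cL^u)\le\delta^2/2$, the maximum in (\ref{3.1}) exceeds $\delta$ for at most $\delta n/2$ columns. We conclude with Proposition \ref{prop2.3}.
\end{proof}

This estimate allows us to argue with deterministic configurations. Let $f\in\cF_u$, let $N_k\to\infty$, and let $\omega_k$ be realizations of $\cL^u$. The scales in (\ref{2.3}) are understood to be evaluated at $N=N_k$. We say that $(N_k,\omega_k)$ is {\it adapted to $f$} if there are $M_k\to\infty$, $\delta_k\to0$ and $\ve_k\to0$ for which the following holds in the configuration $\omega_k$. In each direction, all but at most $\delta_kn$ columns of $\IL_{M_k}$ consist of $\delta_k$-good boxes $B_x$ such that
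\begin{equation}\label{3.3}
|\ell_x(\cL^u)-(f^2*\phi_{\ve_k})(z)|\le2\delta_k\quad\text{whenever }\lfloor N_kz\rfloor\in B_x.
\end{equation}
We call these columns {\it regular}. A subsequence of an adapted sequence is adapted.

\begin{corollary}\label{cor3.3}
Let $f\in\cF_u$ and $J<\infty$. Let $\cG_{k,N}$ be events such that $\cost(\cG_{k,N}\cap\{\rho_N\in O\})\le J$ for each $k\ge1$ and each neighborhood $O$ of $f^2dz$. Then there is a sequence $(N_k,\omega_k)$ adapted to $f$ with $\omega_k\in\cG_{k,N_k}$.
\end{corollary}

\begin{proof}
Set $M_k=k$ and $\delta_k=1/(k+1)$. Choose $\ve_k\le1/k$ so that the complement of $\cR_N=\cR_N(M_k,\delta_k,\ve_k)$ has cost larger than $J$.

For fixed $k$, $(\pi*\cL^u)(y)$ equals $(\rho_N*\phi_{\ve_k})(y/N)$ times a normalizing constant that tends to $1$. The map $\rho\mapsto\rho*\phi_{\ve_k}$ is continuous from $\cM$ to the continuous functions with locally uniform convergence. Also $L/N\to0$. Hence there is a neighborhood $O$ of $f^2dz$ such that, for large $N$, on $\{\rho_N\in O\}$,
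\[
|\ell_x(\pi*\cL^u)-(f^2*\phi_{\ve_k})(z)|\le\delta_k,\quad\text{for }x\in\IL_{M_k}\text{ and }\lfloor Nz\rfloor\in B_x.
\]
Comparing costs, we see that $\cG_{k,N}\cap\{\rho_N\in O\}\cap\cR_N$ is non-empty for infinitely many $N$. We take for $N_k$ a large such $N$, and for $\omega_k$ an element of this event.
\end{proof}

\section{Scaling limits of unions of clusters}

This section contains the central step, Theorem \ref{theo4.1}, which is a deterministic statement. It shows that a union of large clusters can only have a macroscopic boundary where the level is critical. As a first application we control the connection to infinity in Proposition \ref{prop4.2}.

A cluster is {\it large} if it has more than $(2r+1)^d$ sites, possibly infinitely many. Each site $y$ of a large cluster is joined to $S(y,r)$ in $\cV^u$. So large clusters occupy a fraction at most $\alpha_x(\cL^u)$ of $B_x$.

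\begin{theorem}\label{theo4.1}
Let $(N_k,\omega_k)$ be adapted to $f\in\cF_u$, and let $S_k$ be a union of large clusters in the configuration $\omega_k$. Assume that $s_k(z)=1\{\lfloor N_kz\rfloor\in S_k\}$ converges to $s$ in $\cK$. Then there is a measurable $E\subseteq\{f<a_*\}$ such that, almost everywhere,
\begin{equation}\label{4.1}
s=p(f^2)\,1_E\ \text{ on }\{f\ne a_*\},\qquad s\le p(u_*)\ \text{ on }\{f=a_*\}.
\end{equation}
Moreover, $\psi=f1_E+a_*1_{E^c}$ belongs to $H^1_{\rm loc}(\IR^d)$, and
\begin{equation}\label{4.2}
\nabla\psi=1_E\nabla f.
\end{equation}
If each $S_k$ is the union of all large clusters, one can take $E=\{f<a_*\}$.
\end{theorem}

\begin{proof}
We are free to pass to subsequences. For $z\in\IR^d$, let $B_x$ be the box containing $\lfloor N_kz\rfloor$, and set
\[
\ell^{(k)}(z)=\ell_x(\cL^u),\qquad\ov s_k(z)=L^{-d}|S_k\cap B_x|,\qquad\chi_k(z)=1\big\{\ov s_k(z)>\tfrac12p(\ell^{(k)}(z))\big\}.
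\]
Since $L/N_k\to0$, $\ov s_k$ also converges to $s$ in $\cK$. We say that $z$ is {\it $i$-regular} if its box belongs to a regular column in direction $i$. For a fixed cube $Q=[-M,M]^d$ and large $k$,
\begin{equation}\label{4.3}
\text{the points of $Q$ that are not $i$-regular have measure at most $2M\delta_k$.}
\end{equation}
The function $f_k=(f^2*\phi_{\ve_k}+\delta_k)^{1/2}$ is smooth, and $f_k\,\partial_if_k=(f\partial_if)*\phi_{\ve_k}$. By the Cauchy--Schwarz inequality, $(\partial_if_k)^2\le(\partial_if)^2*\phi_{\ve_k}$. Hence
\begin{equation}\label{4.4}
\|\partial_if_k\|_{L^2(\IR^d)}\le\|\partial_if\|_{L^2(\IR^d)}.
\end{equation}
By (\ref{3.3}), $|\ell^{(k)}-f_k^2|\le3\delta_k$ at $i$-regular points. Along a subsequence, by (\ref{4.3}) and the Borel--Cantelli lemma, almost every $z$ is $i$-regular for all $i$ and all large $k$, and satisfies $f_k(z)\to f(z)$ and $\ell^{(k)}(z)\to f(z)^2$.

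The first inequality in (\ref{2.4}) and the upper semicontinuity of $p$ now give $\limsup_k\ov s_k\le p(f^2)$ a.e. Thus $s\le p(f^2)$ a.e., which proves (\ref{4.1}) on $\{f\ge a_*\}$. We treat $\{f<a_*\}$ in three steps.

\medskip\noindent
{\it Step 1: boxes with a level below $u_*$.} Fix $b\in(0,a_*)$ and set $p_0=p(b^2)/2>0$. Call $B_x$ {\it low} if it is $\delta_k$-good and its local level $\ell$ is at most $b^2+3\delta_k$. The function $p$ is uniformly continuous on $(-\infty,u_*]$. So there are $\gamma_k\to0$ such that, for large $k$, every low box satisfies
\[
p(\ell)\ge p_0,\qquad\alpha_x(\cL^u)\le p(\ell)+\gamma_k,\qquad\beta_x(\cL^u)\ge p(\ell)-\gamma_k.
\]
Take $k$ so large that also $\gamma_k<p_0/5$ and $\frac45p_0L^d>(2r+1)^d$. For each low box $B_x$ there is then a large cluster $\cC_x$ of $\cV^u$ with at least $(p(\ell)-\gamma_k)L^d$ sites in $B_x$ and in each of its neighbors. All the other large clusters together have at most $2\gamma_kL^d$ sites in $B_x$.

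If $\cC_x\subseteq S_k$, then $\chi_k=1$ and $|\ov s_k-p(\ell)|\le\gamma_k$ on this box. Otherwise $\ov s_k\le2\gamma_k$ and $\chi_k=0$. In both cases
\begin{equation}\label{4.5}
|\ov s_k-\chi_k\,p(\ell^{(k)})|\le2\gamma_k\quad\text{on low boxes.}
\end{equation}
If $B_{x'}$ is a low neighbor of $B_x$, then $\cC_{x'}$ has at least $\frac45p_0L^d>2\gamma_kL^d$ sites in $B_x$. So $\cC_{x'}=\cC_x$, and
\begin{equation}\label{4.6}
\text{$\chi_k$ takes the same value on neighboring low boxes.}
\end{equation}

\medskip\noindent
{\it Step 2: increments along lines.} Define $\xi_k=\chi_k\,(b-f_k)_+$. We claim that for large $k$, all $i$-regular $z\in Q$ and all $|t|\le1$,
\begin{equation}\label{4.7}
|\xi_k(z+te_i)-\xi_k(z)|\le|t|\int_0^1|\partial_if_k(z+\tau te_i)|\,d\tau.
\end{equation}
The right-hand side is the total variation of $f_k$ on the segment from $z$ to $z+te_i$. The boxes of the points of this segment belong to one regular column. If $f_k<b$ on the whole segment, these boxes are all low. Then $\chi_k$ is constant on the segment by (\ref{4.6}), and (\ref{4.7}) follows. Otherwise $f_k(z')\ge b$ at some point $z'$ of the segment, and
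\[
\xi_k(z)+\xi_k(z+te_i)\le|f_k(z')-f_k(z)|+|f_k(z')-f_k(z+te_i)|.
\]
As $\xi_k\ge0$, this again gives (\ref{4.7}).

Combining (\ref{4.7}) with (\ref{4.3}) and (\ref{4.4}), we find for large $k$ and all $|t|\le1$
\begin{equation}\label{4.8}
\|\xi_k(\cdot+te_i)-\xi_k\|_{L^2(Q)}\le|t|\,\|\partial_if\|_{L^2(\IR^d)}+b\,(2M\delta_k)^{1/2}.
\end{equation}

\medskip\noindent
{\it Step 3: passage to the limit.} The functions $\xi_k$ are uniformly bounded, and (\ref{4.8}) holds for every cube and every direction, with a last term tending to $0$. By the Kolmogorov--Riesz criterion, $(\xi_k)$ is relatively compact in $L^2_{\rm loc}$. Along a subsequence it converges a.e. Since $f_k\to f$ a.e., $\chi_k$ then converges a.e.~on $\{f<b\}$.

We use a diagonal argument over a sequence $b\uparrow a_*$. It shows that $\chi_k$ converges a.e.~on $\{f<a_*\}$. The limit is $\{0,1\}$-valued, so it equals $1_E$ for some $E\subseteq\{f<a_*\}$. For almost every $z$ with $f(z)<b$, the box of $z$ is low for large $k$. By (\ref{4.5}), $\ov s_k\to p(f^2)1_E$ a.e.~on $\{f<a_*\}$, which completes the proof of (\ref{4.1}). If $S_k$ contains all large clusters, then $\chi_k=1$ on low boxes, so $E=\{f<a_*\}$ up to a null set.

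In (\ref{4.8}) we let $k\to\infty$, then $b\uparrow a_*$, then $M\to\infty$. Since $1_E\,(a_*-f)=a_*-\psi$, we get
\[
\|\psi(\cdot+te_i)-\psi\|_{L^2(\IR^d)}\le|t|\,\|\partial_if\|_{L^2(\IR^d)},\quad\text{for }|t|\le1\text{ and }1\le i\le d.
\]
Hence $\psi\in H^1_{\rm loc}(\IR^d)$. It agrees with $f$ on $E$ and with a constant on $E^c$, and (\ref{4.2}) follows.
\end{proof}

The sets $S_k$ in Theorem \ref{theo4.1} are arbitrary unions of large clusters. We use this freedom in the next proof.

\begin{proposition}\label{prop4.2}
There is a $c(u)>0$ such that for large $N$,
\begin{equation}\label{4.9}
\IP\Big[|\cC^u_\infty\cap B(0,N)|<\tfrac12\,p(u)\,|B(0,N)|\Big]\le e^{-c(u)N^{d-2}}.
\end{equation}
\end{proposition}

\begin{proof}
By the {\it density} of a set we mean here the fraction of $B(0,N)$ that it occupies. Let $\cH_N$ be the event that some cluster has density at least $p(u)/2$, and that every other cluster has density smaller than $2^{-d-1}p(u)$. We first show that
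\begin{equation}\label{4.10}
\cost(\cH_N^c)>0.
\end{equation}
Suppose not. By Proposition \ref{prop1.2} iii), $\cost(\cH_N^c\cap\{\rho_N\in O\})=0$ for each neighborhood $O$ of $u\,dz$. Corollary \ref{cor3.3} provides a sequence adapted to the constant function $\sqrt u$, with $\omega_k\notin\cH_{N_k}$.

Apply Theorem \ref{theo4.1} to any unions $S_k$ of large clusters, along any subsequence on which $s_k$ converges. By (\ref{4.2}), $\psi$ is constant. As $\sqrt u\ne a_*$, either $E$ or $E^c$ is a null set. Therefore
\begin{equation}\label{4.11}
\text{the only possible limit points of the densities of $S_k$ are $0$ and $p(u)$.}
\end{equation}
Moreover, the density of the union of all large clusters tends to $p(u)$.

Let $\cC_k$ be a large cluster of maximal density. Suppose that its density tends to $0$ along a subsequence. Adding large clusters one at a time, we could then form unions whose densities tend to $p(u)/2$, in contradiction with (\ref{4.11}). So by (\ref{4.11}) the density of $\cC_k$ tends to $p(u)$. The total density of the other large clusters thus tends to $0$. A cluster that is not large has $o(N_k^d)$ sites. Hence $\omega_k\in\cH_{N_k}$ for large $k$. This contradiction proves (\ref{4.10}).

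Since $|B(0,2N)|\le2^d|B(0,N)|$, on $\cH_N\cap\cH_{2N}$ the clusters singled out by the two events coincide. On $\bigcap_{j\ge0}\cH_{2^jN}$, the cluster singled out by $\cH_N$ is therefore infinite. Now (\ref{4.9}) follows from (\ref{4.10}) and a union bound over $j$.
\end{proof}

\section{The large deviation principle}

We now prove the main theorem, and then apply it to the excess and deficit events and to the simple random walk. Recall $m_N$ and $I_u$ from (\ref{0.5}) and (\ref{0.7}).

\begin{theorem}\label{theo5.1}
Let $d\ge3$ and $0<u<u_*$. The function $I_u$ has compact level sets in $\cK$. For closed $C\subseteq\cK$ and open $U\subseteq\cK$,
\begin{align}
\limsup_NN^{2-d}\log\IP[m_N\in C]&\le-\inf_CI_u,\label{5.1}\\
\liminf_NN^{2-d}\log\IP[m_N\in U]&\ge-\inf_UI_u.\label{5.2}
\end{align}
\end{theorem}

Both bounds rest on a description of the pairs $(\rho,m)\in\cM\times\cK$ that have finite cost. We set
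\[
\cJ(\rho,m)=\sup\big\{\cost\big((\rho_N,m_N)\in W\big);\ W\text{ an open neighborhood of }(\rho,m)\big\}.
\]
This function is lower semicontinuous. By Proposition \ref{prop1.2} i) and the compactness of $\cK$, its level sets are compact, and the usual finite covering argument gives
\begin{equation}\label{5.3}
\cost\big((\rho_N,m_N)\in C\big)\ge\inf_C\cJ,\quad\text{for closed }C\subseteq\cM\times\cK.
\end{equation}

\begin{proposition}\label{prop5.2}
Assume that $\cJ(\rho,m)<\infty$. Then $\rho=f^2dz$ with $f\in\cF_u$, and $\Psi(m)\in\cF_u$. There is a measurable $E\subseteq\{f<a_*\}$ such that $s=1-m$ satisfies (\ref{4.1}) and $\Psi(m)=f1_E+a_*1_{E^c}$. Moreover,
\begin{equation}\label{5.4}
\cJ(\rho,m)\ge\cD(f)=I_u(m)+\cD\big(f-\Psi(m)\big).
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prop1.2} ii), $\rho=f^2dz$ with $f\in\cF_u$ and $\cD(f)\le\cJ(\rho,m)$. Let $(U_k)$ be a decreasing base of open neighborhoods of $m$. Corollary \ref{cor3.3}, with $\cG_{k,N}=\{m_N\in U_k\}$, gives a sequence adapted to $f$ along which $m_{N_k}\to m$. We apply Theorem \ref{theo4.1} with $S_k=\cC^u_\infty$, and obtain $E$ and $\psi$. By (\ref{4.1}), $m=\theta_0(f^2)$ on $E$ and $m\ge\theta_0(u_*)$ on $E^c$. So $\Psi(m)=\psi$.

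By (\ref{4.2}), $\psi$ has finite energy. Thus $\psi-\kappa\in D^1(\IR^d)$ for some constant $\kappa$. Suppose that $\kappa\ne\sqrt u$. On $E$ we have $\psi=f$, so one of $|\psi-\kappa|$ and $|f-\sqrt u|$ is at least $|\kappa-\sqrt u|/2$. Hence $E$ has finite measure. So does $\{f=a_*\}$, and (\ref{4.1}) shows that $1-m$ is integrable. For every large integer $M$, the open set
\[
\big\{m'\in\cK;\ \langle1-m'\rangle_{[-M,M]^d}<p(u)/3\big\}
\]
therefore contains $m$. Proposition \ref{prop4.2}, with $MN$ in place of $N$, gives $\cJ(\rho,m)\ge c(u)M^{d-2}$. As $M$ is arbitrarily large, this contradicts $\cJ(\rho,m)<\infty$.

Hence $\psi\in\cF_u$ and $I_u(m)=\cD(\psi)$. The equality in (\ref{5.4}) follows from (\ref{4.2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo5.1}]
The upper bound (\ref{5.1}) follows from (\ref{5.3}) and (\ref{5.4}).

Write $\theta_*=\theta_0(u_*)$. To see that the level sets of $I_u$ are closed, let $m^{(j)}\to m$ with $I_u(m^{(j)})\le J$. Along a subsequence, $\Psi(m^{(j)})$ converges a.e.~to some $\psi\in\cF_u$ with $\cD(\psi)\le J$. Then $m^{(j)}\to\theta_0(\psi^2)$ a.e.~on $\{\psi<a_*\}$, and $\liminf_jm^{(j)}\ge\theta_*$ a.e.~on $\{\psi=a_*\}$. Hence $\Psi(m)=\psi$ and $I_u(m)\le J$.

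We turn to (\ref{5.2}). Let $m\in U$ and $I_u(m)<J<\infty$. We first construct $f\in\cF_u$, with $f-\sqrt u$ Lipschitz and compactly supported, and a finite, possibly empty, union $H$ of disjoint closed cubes parallel to the axes, such that
\begin{equation}\label{5.5}
\theta_0(f^2)\in U,\qquad\cD(f)<J,\qquad\{f<a_*\}=H^c,\qquad\{f=a_*\}=\partial H.
\end{equation}
The cubes serve to produce densities between $\theta_*$ and $1$, in case $\theta_0$ jumps at $u_*$. With $\psi=\Psi(m)$ we have
\[
m=\theta_0(\psi^2)+w,\quad\text{where }0\le w\le(1-\theta_*)1_{\{\psi=a_*\}}.
\]
We modify $(\psi,w)$ twice, keeping $\theta_0(\psi^2)+w\in U$ and $\cD(\psi)<J$.

First, let $\varphi_j\in C_c^\infty(\IR^d)$ converge to $\psi-\sqrt u$ in energy and a.e. For $t>0$ set
\[
\psi_{j,t}=\big(\sqrt u+(1+t)\varphi_j\big)_+\wedge a_*,\qquad G_{j,t}=\big\{\sqrt u+(1+t)\varphi_j>a_*\big\}.
\]
Almost every point of $\{\psi=a_*\}$ lies in $G_{j,t}$ for large $j$. So, as $j\to\infty$ and then $t\to0$, the function $\theta_0(\psi_{j,t}^2)+w1_{G_{j,t}}$ converges a.e.~to $m$. Also $\cD(\psi_{j,t})\le(1+t)^2\cD(\varphi_j)$. We may thus assume that $\psi-\sqrt u$ is Lipschitz with compact support, and that $w$ vanishes outside a bounded open set $G$ on which $\psi=a_*$.

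Second, take a fine cubic grid. In each cell contained in $G$, place a strictly smaller concentric closed cube, and let $H$ be the union of these cubes. Their volumes can be chosen so that $(1-\theta_*)1_H$ and $w$ have nearly the same average in each such cell. Then $(1-\theta_*)1_H\to w$ in $\cK$ as the mesh tends to $0$. We may thus assume that $w=(1-\theta_*)1_H$ with $H\subseteq G$.

Now let $\zeta_0\in C_c^\infty(\IR^d)$ take values in $[0,1]$ and equal $1$ on the compact set $\{\psi=a_*\}$. For $t\in(0,1)$ set
\[
f=\psi\cdot\Big(1+t\,\zeta_0\cdot\big({\rm dist}(\cdot,H^c)\wedge1-{\rm dist}(\cdot,H)\wedge1\big)\Big).
\]
The last two conditions of (\ref{5.5}) hold. As $t\to0$, we have $\cD(f)\to\cD(\psi)$ and $\theta_0(f^2)\to\theta_0(\psi^2)+(1-\theta_*)1_H$ a.e. So (\ref{5.5}) holds for small $t$.

Next we claim that
\begin{equation}\label{5.6}
\cJ(f^2dz,m')=\infty\quad\text{unless }m'=\theta_0(f^2).
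\end{equation}
Indeed, suppose that $\cJ(f^2dz,m')<\infty$, and let $E\subseteq H^c$ be given by Proposition \ref{prop5.2}. On the connected open set $H^c$, the function $1_E=(a_*-\Psi(m'))/(a_*-f)$ belongs to $H^1_{\rm loc}$. It takes only two values, so it is constant. It cannot vanish identically, since $\Psi(m')\in\cF_u$. Hence $E=H^c$ up to a null set. As $\partial H$ is a null set, (\ref{4.1}) gives $m'=\theta_0(f^2)$.

By (\ref{5.6}), each point of the compact set $\{f^2dz\}\times(\cK\setminus U)$ has a product neighborhood of cost larger than $J$. Extracting a finite cover, we find a neighborhood $O$ of $f^2dz$ with $\cost(\rho_N\in O,\,m_N\notin U)>J$. We have
\[
\IP[m_N\in U]\ge\IP[\rho_N\in O]-\IP[\rho_N\in O,\ m_N\notin U].
\]
Since $\cD(f)<J$, Proposition \ref{prop1.2} iv) shows that the left-hand side of (\ref{5.2}) is at least $-J$. This proves (\ref{5.2}).
\end{proof}

\begin{corollary}\label{cor5.3}
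Let $0<u<u_*$. Let $D$ be a bounded Borel set of positive volume with Lebesgue-null boundary, and $D_N=(ND)\cap\IZ^d$. Then (\ref{0.8}) and (\ref{0.9}) hold.

Further, let $\cA_N$ be the event in (\ref{0.8}), resp.~(\ref{0.9}). Let $Z$ be the set of pairs $(\Psi(m)^2dz,m)$, where $m$ minimizes $I_u$ under the constraint $\langle m\rangle_D\ge\nu$, resp.~$\langle m\rangle_D\le\nu$. Then for every open $W\supseteq Z$,
\begin{equation}\label{5.7}
\limsup_NN^{2-d}\log\IP\big[(\rho_N,m_N)\notin W\,\big|\,\cA_N\big]<0.
\end{equation}
\end{corollary}

\begin{proof}
The map $m\mapsto\langle m\rangle_D$ is continuous on $\cK$, and $|D_N\setminus\cC^u_\infty|/|D_N|-\langle m_N\rangle_D$ tends to $0$ uniformly in the configuration. Fix $\zeta\in C_c^\infty(\IR^d)$ with values in $[0,1]$ and equal to $1$ on $D$.

Consider the excess event, and let $J=\min\{I_u(m);\,\langle m\rangle_D\ge\nu\}$. If $\varphi$ is admissible in (\ref{0.4}), as $a_*\zeta$ is, then $m=\ov\theta_0((\sqrt u+\varphi)^2)$ satisfies $\Psi(m)=(\sqrt u+\varphi)\wedge a_*$. So $J\le\cD(\varphi)<\infty$. Conversely, let $m$ attain $J$. Then $\varphi=(\Psi(m)-\sqrt u)_+$ is admissible in (\ref{0.4}), and $\cD(\varphi)\le J$. Thus $J=\ov J_{u,\nu}$.

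For the upper bound in (\ref{0.8}), apply (\ref{5.1}) to $\{\langle m\rangle_D\ge\nu-\eta\}$ and let $\eta\to0$, using the compactness of the level sets. For the lower bound, let $m$ attain $J$, and set $m^{(t)}=\ov\theta_0((\Psi(m)+t\zeta)^2)$ for $t>0$. On $D$ we have $m^{(t)}\ge m$, with strict inequality wherever $m<1$. As $\nu<1$, it follows that $\langle m^{(t)}\rangle_D>\nu$. Also $I_u(m^{(t)})\le\cD(\Psi(m)+t\zeta)$, which tends to $J$ as $t\to0$. So (\ref{5.2}) completes the proof of (\ref{0.8}).

For the deficit event, we pass from $\varphi$ to $m=\theta_0((\sqrt u-\varphi)^2)$, and from $m$ to $\varphi=(\sqrt u-\Psi(m))_+$. This shows that $\min\{I_u(m);\,\langle m\rangle_D\le\nu\}=\un J_{u,\nu}\le u\,\cD(\zeta)$. For a minimizer $m$ we use $m^{(t)}=\theta_0((\Psi(m)-t\zeta)_+^2)$. On $D$ it is at most $m$, and strictly smaller wherever $m>0$. As $\nu>0$, we get $\langle m^{(t)}\rangle_D<\nu$, and (\ref{0.9}) follows as above.

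We prove (\ref{5.7}) for the excess event; the other case is the same. Let
\[
C_\eta=\{(\rho,m)\notin W;\ \langle m\rangle_D\ge\nu-\eta\}.
\]
By (\ref{5.3}) and (\ref{0.8}), it suffices to find $\eta>0$ with $\inf_{C_\eta}\cJ>\ov J_{u,\nu}$. If there were none, the compactness of the level sets of $\cJ$ would give $(f^2dz,m)\in C_0$ with $\cJ(f^2dz,m)\le\ov J_{u,\nu}$. By (\ref{5.4}), $m$ would be a minimizer and $\cD(f-\Psi(m))=0$. As $f-\Psi(m)\in D^1(\IR^d)$, this forces $f=\Psi(m)$. The pair would then belong to $Z\subseteq W$, a contradiction.
\end{proof}

Finally we consider the simple random walk. Let $\cC_\infty$ be the union of the infinite components of the complement of its range. Let $\ov J_{0,\nu}$ be defined by (\ref{0.4}) with $u=0$. In the next statement only the upper bound is new. We derive it by letting $u\to0$, as in \cite[Corollary 5.3]{SzBub}. The lower bound comes from Chiarini and Nitzschner \cite{ChNi}.

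\begin{corollary}\label{cor5.4}
For $D=[-1,1]^d$ and $0<\nu<1$,
\begin{equation}\label{5.8}
\lim_NN^{2-d}\log P_0\big[|D_N\setminus\cC_\infty|\ge\nu|D_N|\big]=-\ov J_{0,\nu}.
\end{equation}
\end{corollary}

\begin{proof}
Let $u>0$ be so small that $\theta_0(u)<\nu$ and $u<u_*$, and let $\zeta$ be as above. Conditionally on $0\in\cI^u$, the set $\cI^u$ contains the range of a walk with law $P_0$. So the probability in (\ref{5.8}) is at most that in (\ref{0.8}) divided by $\IP[0\in\cI^u]$. If $\varphi$ is admissible for $\ov J_{u,\nu}$, then $\varphi+\sqrt u\,\zeta$ is admissible for $\ov J_{0,\nu}$. Hence $(\ov J_{0,\nu})^{1/2}\le(\ov J_{u,\nu})^{1/2}+(u\,\cD(\zeta))^{1/2}$. Letting $u\to0$ gives the upper bound.

Let $\theta_R(v)$ be the probability that $0$ is not joined to $S(0,R)$ in $\cV^v$, so that $\theta_R\uparrow\theta_0$ as $R\to\infty$. The main theorem of \cite{ChNi}, for the local function called $F_3$ there, yields the following. If $\varphi\in C_c^\infty(\IR^d)$ and $\langle\theta_R(\varphi^2)\rangle_D>\nu$, then with probability at least $\exp\{-(\cD(\varphi)+o(1))N^{d-2}\}$ the range disconnects more than $\nu|D_N|$ sites $x\in D_N$ from $S(x,R)$. Such sites are not in $\cC_\infty$.

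If $\varphi$ is admissible for $\ov J_{0,\nu}$ and $t>0$, then $\langle\theta_0((\varphi+t\zeta)^2)\rangle_D>\nu$. By Fatou's lemma and the lower semicontinuity of $\theta_0$, this strict inequality persists for good approximations of $\varphi+t\zeta$ in $C_c^\infty(\IR^d)$. It then persists when $\theta_0$ is replaced by $\theta_R$ with $R$ large. Letting $t\to0$ gives the lower bound.
\end{proof}

\begin{remark}\rm
1) Let $D=[-1,1]^d$ and $R_N\ge2N$. The set $D_N\setminus\cC^u_{R_N}$ lies between $D_N\setminus\cC^u_{2N}$ and $D_N\setminus\cC^u_\infty$. By (\ref{0.3}) and (\ref{0.8}), the rate in (\ref{0.3}) is unchanged when $2N$ is replaced by $R_N$, however fast $R_N$ grows.

\smallskip\noindent
2) The occupation-time profiles appearing in (\ref{5.7}) never exceed $u_*$. They equal $u_*$ wherever the infinite cluster has zero density. We do not determine whether the minimizers in (\ref{0.4}) reach the value $\sqrt{u_*}-\sqrt u$ on a set of positive measure when $\nu$ is close to $1$. That question, discussed in \cite[Remark 5.2 3)]{SzBub}, involves the behavior of $\theta_0$ near $u_*$. \hfill$\square$
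\end{remark}

\begin{thebibliography}{99}
\small
\item[] Numbered statements are quoted from the arXiv versions where these are listed.

\bibitem{Ce} R.~Cerf. {\it Large deviations for three dimensional supercritical percolation}. Ast\'erisque 267, 2000.

\bibitem{ChNi20} A.~Chiarini and M.~Nitzschner. Entropic repulsion for the occupation-time field of random interlacements conditioned on disconnection. {\it Ann. Probab.} 48:1317--1351, 2020.

\bibitem{ChNi} A.~Chiarini and M.~Nitzschner. Lower bounds for bulk deviations for the simple random walk on $\IZ^d$, $d\ge3$. {\it Ann. Inst. Henri Poincar\'e Probab. Stat.}, to appear. arXiv:2312.17074.

\bibitem{CGPV} F.~Comets, C.~Gallesco, S.~Popov and M.~Vachkovskaia. On large deviations for the cover time of two-dimensional torus. {\it Electron. J. Probab.} 18, 2013.

\bibitem{DGRST} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo and A.~Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

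\bibitem{Ga} G.~P.~Galdi. {\it An introduction to the mathematical theory of the Navier--Stokes equations}. Second edition, Springer, 2011.

\bibitem{KOV} C.~Kipnis, S.~Olla and S.~R.~S.~Varadhan. Hydrodynamics and large deviation for simple exclusion processes. {\it Comm. Pure Appl. Math.} 42:115--137, 1989.

\bibitem{LiSz} X.~Li and A.-S.~Sznitman. Large deviations for occupation time profiles of random interlacements. {\it Probab. Theory Relat. Fields} 161:309--350, 2015. arXiv:1304.7477.

\bibitem{LiLo} E.~Lieb and M.~Loss. {\it Analysis}. Second edition, AMS, 2001.

\bibitem{NiSz} M.~Nitzschner and A.-S.~Sznitman. Solidification of porous interfaces and disconnection. {\it J. Eur. Math. Soc.} 22:2629--2672, 2020.

\bibitem{Pi} A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. {\it Probab. Theory Relat. Fields} 104:427--466, 1996.

\bibitem{PoTe} S.~Popov and A.~Teixeira. Soft local times and decoupling of random interlacements. {\it J. Eur. Math. Soc.} 17:2545--2593, 2015.

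\bibitem{SiSz} V.~Sidoravicius and A.-S.~Sznitman. Percolation for the vacant set of random interlacements. {\it Comm. Pure Appl. Math.} 62:831--858, 2009.

\bibitem{Sz10} A.-S.~Sznitman. Vacant set of random interlacements and percolation. {\it Ann. Math.} 171:2039--2087, 2010.

\bibitem{Sz12} A.-S.~Sznitman. An isomorphism theorem for random interlacements. {\it Electron. Commun. Probab.} 17, 2012.

\bibitem{Sz17} A.-S.~Sznitman. Disconnection, random walks, and random interlacements. {\it Probab. Theory Relat. Fields} 167:1--44, 2017. arXiv:1412.3960.

\bibitem{SzBulk} A.-S.~Sznitman. On bulk deviations for the local behavior of random interlacements. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 56, 2023. arXiv:1906.05809.

\bibitem{SzC1} A.-S.~Sznitman. On the $C^1$-property of the percolation function of random interlacements and a related variational problem. In {\it In and Out of Equilibrium 3}, Birkh\"auser, 2021.

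\bibitem{SzExc} A.-S.~Sznitman. Excess deviations for points disconnected by random interlacements. {\it Probab. Math. Phys.} 2:563--611, 2021. arXiv:2009.00601.

\bibitem{SzBub} A.-S.~Sznitman. On the cost of the bubble set for random interlacements. {\it Invent. Math.} 233, 2023. arXiv:2105.12110.

\bibitem{Te} A.~Teixeira. On the uniqueness of the infinite cluster of the vacant set of random interlacements. {\it Ann. Appl. Probab.} 19:454--466, 2009.
\end{thebibliography}

\end{document}
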